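\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbf R}
\newcommand{\bB}{\mathbf B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Higher property $(T)$ in the optimal rank]{Higher property $(T)$ for Steinberg groups and noncommutative universal lattices in the optimal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
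Ershov and Jaikin-Zapirain proved that the Steinberg group $St_n(R)$ over a finitely generated ring has no first cohomology with unitary coefficients when $n\geq 3$. We show that the second cohomology vanishes as well when $n\geq4$, again for every finitely generated ring. For algebras over $\Fq$, $q\geq 4$, we treat all degrees up to $n-2$. In particular, $EL_n(\Fq\la y_1,\ldots,y_d\ra)$ has no unitary cohomology in degrees $1,\ldots,n-2$. Both bounds are optimal.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The main results}
All rings are associative with $1$. Following Bader and Sauer \cite{BS1}, a group $G$ has \emph{property $[T_m]$} if $H^j(G,V)=0$ for $1\leq j\leq m$ and every unitary representation $V$. It has \emph{property $(T_m)$} if this holds whenever $V^G=0$. For countable groups and $m=1$, both conditions are equivalent to Kazhdan's property $(T)$.

Ershov and Jaikin-Zapirain \cite[Theorems 1.1 and 6.2]{EJ} proved that $St_n(R)$, and hence its quotient $EL_n(R)$, has $[T_1]$ for every finitely generated ring $R$ and $n\geq 3$. We strengthen this without any further assumption on $R$.

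\begin{Theorem}\label{thm:main}
For every finitely generated ring $R$ and every $n\geq 4$, the group $St_n(R)$ has property $[T_2]$.
\end{Theorem}

\begin{Corollary}\label{cor:main}
Let $R$ be a finitely generated ring and $n\geq4$.
\begin{itemize}
\item[(a)] If $R$ is commutative, then $EL_n(R)$ has property $(T_2)$.
\item[(b)] If $R$ is finitely presented, then $St_n(R)$ is Frobenius stable in the sense of \cite{DGLT}.
\end{itemize}
\end{Corollary}

Over finite fields we reach all degrees below the rank.

\begin{Theorem}\label{thm:free}
Let $q\geq 4$ and $n\geq 3$. For every $d$, the group $EL_n(\Fq\la y_1,\ldots,y_d\ra)$ has property $[T_{n-2}]$.
\end{Theorem}

For a general algebra we state the result for the \emph{Volodin space} $X_n(R)$. This is the union, inside $BGL_n(R)$, of the classifying spaces of the groups of unitriangular matrices for the $n!$ orderings of the indices. Its fundamental group is $St_n(R)$, so its first cohomology is that of the Steinberg group.

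\begin{Theorem}\label{thm:volodin}
Let $R$ be a finitely generated $\Fq$-algebra, $q\geq4$ and $n\geq3$.
\begin{itemize}
\item[(a)] If $V$ is a unitary representation of $St_n(R)$ without nonzero invariant vectors, then $H^j(X_n(R);V)=0$ for all $j\leq n-2$.
\item[(b)] If $R$ has stable rank at most $r$, where $r\geq 2$, then $EL_n(R)$ has property $(T_{n-r})$.
\end{itemize}
\end{Theorem}

\begin{Remark}
The lattice $SL_n(\Fq[y])$ has nonzero $\ell^2$-cohomology in degree $n-1$ (see \cite{PST}). It equals $St_n(\Fq[y])$ by \cite{Si}, and it is a retract of the group in Theorem~\ref{thm:free} for $d\geq1$. Hence Theorem~\ref{thm:main} fails for $n=3$, and the range in Theorem~\ref{thm:free} is optimal. So is the range in Theorem~\ref{thm:volodin}(a): take $R=\Fq$ and a cuspidal representation in \eqref{eq:finitefield} below.
\end{Remark}

\subsection{Higher property $(T)$: earlier work}
The theorem of \cite{EJ} was preceded by work of Shalom and Vaserstein on commutative rings and by Kassabov's results on relative property $(T)$. It has since been extended to other root systems \cite{EJK} and, for commutative rings, to actions on uniformly convex spaces \cite{Op}. A new proof for large $n$ appears in \cite{SS}. These results all concern degree one.

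Vanishing in higher degrees begins with Garland's theorem for groups acting on buildings, developed further in \cite{DJ,GO} and applied to stability in \cite{DGLT}. Bader and Sauer \cite{BS1} proved $(T_{r-1})$ for lattices in simple Lie groups of rank $r$, and so $(T_{n-2})$ for $SL_n(\Z)$; see also the survey \cite{BS2} and the $L^p$ version \cite{BBBS}. Their proof uses the ambient Lie group and polynomial filling inequalities. Marchionna \cite{Ma} has recently studied higher property $(T)$ for twin building lattices. The group $SL_n(\Fq[y])$ belongs to that setting, and we claim no novelty for the case $d=1$ of Theorem~\ref{thm:free}. For a general ring there is no ambient semisimple group to work with.

\subsection{About the proofs}
To prove Theorem~\ref{thm:main} we must split an extension of $St_n(R)$ by $V$. We split it over each unitriangular subgroup and then make the splittings agree. The second step is a statement about subspaces of a Hilbert space (Theorem~\ref{thm:exact}), valid in all degrees up to $n-2$. It uses the theorem of \cite{EJ} as an input.

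The first step cannot be done directly, since infinite nilpotent groups have plenty of unitary cohomology. We measure how far the extension is from splitting on a large finite subset of $R$, and show that this quantity controls the relations among bounded sums and products of elements of the subset. This plays the part of the polynomial filling inequalities in \cite{BS1}. We then rescale and pass to an ultralimit. There the extension does split over suitable nilpotent subgroups, and the projections onto their fixed spaces satisfy the relations needed for the second step.

Theorems~\ref{thm:free} and \ref{thm:volodin} combine the decomposition theorem of \cite{DJ,GO} with a filtration by distance from a base alcove, of the kind used by Abramenko \cite{Ab}. For Theorem~\ref{thm:free} we also construct an analogue, for free algebras, of Soul\'e's description \cite{So} of the building on which $SL_n(\Fq[y])$ acts.

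\subsection{Organization of the paper}
Section~2 contains the Hilbert space theorem. Sections~3 and 4 supply the algebraic and the analytic preparation for Theorem~\ref{thm:main}, which is proved in Section~5. Section~6 treats algebras over finite fields and depends only on Section~2.

We write $[g,h]=ghg^{-1}h^{-1}$. The group $St_n(R)$ has generators $x_{ij}(r)$, for $i\neq j$ and $r\in R$, which are additive in $r$ and satisfy
\[
[x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)\quad(i\neq k),\qquad [x_{ij}(r),x_{kl}(s)]=1\quad(j\neq k,\ i\neq l).
\]
Unitriangular groups are identified with their canonical copies in $St_n(R)$. For standard facts on property $(T)$ see \cite{BHV}.

\section{Projections indexed by roots}

Let $n\geq2$ and $\mathbb A=\mathbb R^n/\mathbb R(1,\ldots,1)$. The hyperplanes $t_i=t_j$ cut $\mathbb A$ into relatively open simplicial cones, called \emph{faces}; those of dimension $n-1$ are \emph{chambers}. Write $E\leq F$ if $E$ lies in the closure of $F$. The \emph{Tits product} $EF$ is the face containing $e+\eps f$ for $e\in E$, $f\in F$ and small $\eps>0$. It is associative, $E\leq EF$, and $EF=F$ if $E\leq F$.

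Let $\cC$ be the augmented simplicial chain complex of the unit sphere, with a generator $[F]$ in degree $\dim F$ for each face, including $F=0$. Its homology lies in degree $n-1$. For $H\neq0$, the subcomplex $\cC(H)$ spanned by the faces $F\leq H$ is acyclic.

\begin{Definition}
Orthogonal projections $P_{ij}$, $1\leq i\neq j\leq n$, on a Hilbert space $W$ form an \emph{admissible family} if
\begin{itemize}
\item[(P1)] $P_{ij}$ and $P_{kl}$ commute when $j\neq k$ and $i\neq l$;
\item[(P2)] $P_{ik}P_{ij}P_{jk}=P_{ik}P_{jk}P_{ij}$ for distinct $i,j,k$.
\end{itemize}
Let $W_F$ be the intersection of the spaces $P_{ij}W$ with $t_i>t_j$ on $F$, and let $P_F$ be the projection onto it. Thus $W_0=W$, and $K=\bigoplus_F W_F\otimes[F]$ is a subcomplex of $W\otimes\cC$.
\end{Definition}

\begin{Theorem}\label{thm:exact}
Suppose that an admissible family satisfies $\|P_FP_{-F}\|<1$ for all $F\neq0$. Then $H_p(K)=0$ for all $p\geq1$.
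\end{Theorem}

The complex $K$ is modelled on Wagoner's complex \cite{Wa}. The next lemma is a form of the transitivity relation of Kapranov and Schechtman \cite{KaS}. The alternating sum used after it is familiar from \cite{AM}, and Bo\.zejko and Speicher \cite{BoS} use a similar sum to prove invertibility.

\begin{Lemma}\label{lem:tits}
For an admissible family, $P_EP_F=P_{EF}P_F$ for all faces $E,F$.
\end{Lemma}
\begin{proof}
A ray is determined by the set $S$ of indices of its larger coordinates, and $P_S=\prod_{i\in S,j\notin S}P_{ij}$. This projection commutes with $P_{kl}$ whenever $t_k\geq t_l$ on the ray. For $k\in S$, $l\notin S$ this is (P1). For $k,l\in S$, the projection $P_{kl}$ commutes with each $P_{kj}P_{lj}$ by (P2) and with the other factors by (P1). The case $k,l\notin S$ is symmetric.

Hence the projections of the rays of $E$ commute, their product is $P_E$, and $P_E$ commutes with $P_{kl}$ whenever $t_k=t_l$ on $E$. Therefore $P_EW_F\subseteq W_{EF}\subseteq W_E$, which gives the result.
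\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In the monoid ring of faces put $\mathsf s=\sum_E(-1)^{\dim E}E$. We have the Witt identity
\begin{equation}\label{eq:witt}
\mathsf sF=\sum_{H\geq -F}(-1)^{\dim H}H.
\end{equation}
Indeed, let $H$ be given inside its span by $\alpha_1,\ldots,\alpha_m>0$, where $m=\dim H$. Then $EF=H$ exactly when $F$ lies in this span, $E\leq H$, and $\alpha_l(E)>0$ for each $l$ with $\alpha_l(F)\leq0$. The signed count of these $E$ is zero unless all $\alpha_l(F)\leq0$, in which case $E=H$ is the only one.

\emph{A contraction.} Let $\mathsf S=\sum_E(-1)^{\dim E}P_E$, a self-adjoint operator. By Lemma~\ref{lem:tits} and \eqref{eq:witt},
\[
\mathsf SP_F=\sum_{H\geq-F}(-1)^{\dim H}P_HP_F,
\]
so $\mathsf SW_F\subseteq W_{-F}$. The closed span $W^{(p)}$ of the $W_F$ with $\dim F\geq p$ is thus $\mathsf S$-invariant. Let $\lambda=\max_{F\neq 0}\|P_FP_{-F}\|$, fix $p\geq1$, and let $\pi$ be the projection onto the orthogonal complement of $W^{(p+1)}$. If $\dim F=p$ and $\xi\in W_F$, then $\mathsf S\pi\xi=\pm\pi P_{-F}\xi$. Iterating gives $\|\mathsf S^m\pi\xi\|\leq\lambda^m\|\xi\|$, so $\pi\xi$ lies in the spectral subspace of $\mathsf S$ for $[-\lambda,\lambda]$. These vectors span a dense subspace of $W^{(p)}\ominus W^{(p+1)}$. Hence $\mathsf S$ has norm at most $\lambda$ on $W^{(1)}$.

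Let $a:\cC\to\cC$ be induced by the antipodal map. Then $\tau=\mathsf S\otimes a$ is a chain map of $K$, of norm at most $\lambda<1$ in positive degrees. So $1-\tau$ is bijective on the cycles of each positive degree, and it remains to show that it is null-homotopic.

\emph{A homotopy.} Let $D=\bigoplus_H H\otimes\cC(H)$. A face $F$ acts on $D$ by the chain map $(H\otimes c)F=HF\otimes c$. By \eqref{eq:witt} the element
\[
z_F=F\otimes[F]-\mathsf sF\otimes a[F]
\]
lies in $D$, and $\partial z_F=\sum_E[F:E]\,z_EF$, where $[F:E]$ are the incidence numbers. Moreover, every $z_F$, including $z_0$, lies in the acyclic subcomplex $D'=\bigoplus_{H\neq0}H\otimes\cC(H)$, which the action preserves. By induction on $\dim F$ we can choose $h_F\in D'$ with
\[
\partial h_F=z_F-\sum_E[F:E]\,h_EF,
\]
since the right side is a cycle. For $\xi\in W_F$ define a chain map $\mathrm{ev}_\xi:D\to K$ by $H\otimes c\mapsto P_H\xi\otimes c$. Lemma~\ref{lem:tits} gives $\mathrm{ev}_\xi(zF)=\mathrm{ev}_\xi(z)$. Hence $h(\xi\otimes[F])=\mathrm{ev}_\xi(h_F)$ satisfies $\partial h+h\partial=1-\tau$.
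\end{proof}

\section{Short relations in Steinberg groups}

Let $n\geq4$ and let $Y$ be a finite alphabet. Words may be empty, and $|w|$ denotes length. For elements $x_{ij}(w)$, $|w|\leq m$, of some group, consider the relations
\begin{itemize}
\item[$(a_m)$] $[x_{ij}(u),x_{jk}(v)]=x_{ik}(uv)$ for $i\neq k$ and $|uv|\leq m$;
\item[$(b_m)$] $[x_{ij}(u),x_{kl}(v)]=1$ for $j\neq k$, $i\neq l$, $|u|,|v|\leq m$ and $|uv|\leq m+2$.
\end{itemize}
We call $(a_3)$ and $(b_3)$ the \emph{short relations}. Each involves at most five letters.

The next result is a variant of the finite presentation theorem of Krsti\'c and McCool \cite{KM}. What matters here is that the relations do not grow with $Y$. The hypothesis on $M$ reflects the $2$-torsion in the Schur multiplier of $St_4$ found in \cite{KS}.

\begin{Proposition}\label{prop:short}
Let $\Gamma$ be an extension of $St_n(\Z\la Y\ra)$ by a group $M$ without elements of order $2$. If lifts to $\Gamma$ of the $x_{ij}(w)$, $|w|\leq3$, satisfy the short relations, then they extend to a splitting.
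\end{Proposition}
\begin{proof}
Denote the lifts again by $x_{ij}(w)$. We pass from $(a_m),(b_m)$ to $(a_{m+1}),(b_{m+1})$ for each $m\geq3$. Once this is done, extending $x_{ij}$ additively from words to the whole ring gives the splitting.

We use two observations. First, suppose that $(a_{m'})$ holds for nonempty $u,v$, and that $(b_{m'})$ holds when $\min(|u|,|v|)\leq1$. Then
\begin{equation}\label{eq:row}
\text{$x_{ij}(u)$ and $x_{kl}(v)$ commute if $i=k$ or $j=l$, for all $|u|,|v|\leq m'$.}
\end{equation}
For $i=k$, choose $p\notin\{i,j,l\}$, write $x_{il}(v'y)=[x_{ip}(v'),x_{pl}(y)]$ with $y$ a letter, and use induction on $|v|$. The case $j=l$ is symmetric. In particular, \eqref{eq:row} holds for $m'=m$.

Second, let $i,j,k,l$ be distinct, and put $f=x_{ij}(a)$, $g=x_{jk}(b)$, $h=x_{kl}(c)$, $d=[f,g]$ and $e=[g,h]$. Then
\begin{equation}\label{eq:assoc}
[f,h]=[d,e]=[e,h]=1\quad\Longrightarrow\quad[f,e]=[d,h],
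\end{equation}
because $fef^{-1}=[dg,h]=e[d,h]$ and $e$ commutes with $[d,h]$.

\emph{Step 1: new generators.} Let $|w|=m+1$. If $w=abc$ with $a,c$ nonempty and $|b|\leq1$, then \eqref{eq:assoc} applies and gives
\[
[x_{ij}(a),x_{jl}(bc)]=[x_{ik}(ab),x_{kl}(c)].
\]
So $[x_{ij}(u),x_{jl}(v)]$ depends neither on $j$ nor on the factorization $w=uv$ into nonempty words. We call it $x_{il}(w)$.

\emph{Step 2: commutation with letters.} We show that $z=x_{il}(w)$ commutes with $g=x_{jk}(v)$ if $|v|\leq1$, $j\neq l$ and $k\neq i$. If some index $p$ differs from $i,j,k,l$, write $z$ as a commutator with middle index $p$; both entries commute with $g$. Otherwise $i,j,k,l$ are distinct. Write $w=yw'$ with $y$ a letter, so that $z=[f,e']$ with $f=x_{ij}(y)$ and $e'=x_{jl}(w')$. The element $d=[f,g]=x_{ik}(yv)$ commutes with $f$ and $e'$ by $(b_m)$. Hence $gzg^{-1}=[d^{-1}f,e']=z$.

Now \eqref{eq:row} holds for $m'=m+1$. Also \eqref{eq:assoc} applies when $w=abc$, $|b|=1$, and $a$ or $c$ is empty. This gives the remaining cases of $(a_{m+1})$.

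\emph{Step 3: the remaining commutators.} Fix distinct $i,j,k,l$. For words with $|uv|=m+3$ and $|u|,|v|\geq2$, put
\[
\gamma(u,v)=[x_{ik}(u),x_{jl}(v)],\qquad \gamma'(u,v)=[x_{il}(u),x_{jk}(v)].
\]
These elements lie in $M$, and only $\gamma(u,v)=1$ is left to prove. Conjugate $[x_{jk}(u),x_{jl}(v)]=1$ by $x_{ij}(a)$, and conjugate $[x_{il}(u),x_{jl}(v)]=1$ by $x_{lk}(a)^{-1}$. By \eqref{eq:row} the results are
\[
\gamma(au,v)=\gamma'(av,u),\qquad \gamma(ua,v)=\gamma'(u,va)^{-1},
\]
whenever $|auv|=m+3$ and $|u|,|v|\geq2$. For empty $a$ they give $\gamma(u,v)=\gamma'(v,u)=\gamma'(u,v)^{-1}$. Therefore
\[
\gamma(au,v)=\gamma(u,av),\qquad\gamma(ua,v)=\gamma(u,va),\qquad\gamma(u,v)=\gamma(v,u)^{-1}.
\]
Write $u$ followed by the reverse of $v$ around a circle, with two marks separating them. The first two identities, with $|a|=1$, move the marks freely as long as both arcs have length at least $2$. Since $m+3\geq6$, any two adjacent letters $y_1,y_2$ can be made the initial letters of a first argument of length at least $4$. Then
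\[
\gamma(y_1y_2u,v)=\gamma(u,y_1y_2v)=\gamma(y_1u,y_2v)=\gamma(y_2y_1u,v).
\]
So $\gamma(u,v)$ depends only on the multiset of letters of $uv$. Thus $\gamma(u,v)=\gamma(v,u)=\gamma(u,v)^{-1}$, and $\gamma(u,v)=1$.
\end{proof}

Let $\Phi_Y$ be the free group on the symbols $x_{ij}(w)$, $|w|\leq3$, and let $\cN_Y$ be the kernel of $\Phi_Y\to St_n(\Z\la Y\ra)$.

\begin{Corollary}\label{cor:relations}
The short relators generate $\mathbb Q\otimes\cN_Y^{ab}$ over the rational group ring. Hence for each $\rho\in\cN_Y$ there is a constant $c_\rho$ such that every equivariant homomorphism $\phi$ from $\cN_Y$ to a unitary representation of $St_n(\Z\la Y\ra)$ satisfies $\|\phi(\rho)\|\leq c_\rho\max_{\rho'\ \mathrm{short}}\|\phi(\rho')\|$.
\end{Corollary}
\begin{proof}
Let $M$ be the quotient by the submodule generated by the short relators, and push the extension $\Phi_Y$ out along $\cN_Y\to M$. By Proposition~\ref{prop:short}, the image of $\Phi_Y$ is a complement to $M$. So $\cN_Y\to M$ is zero, and $M=0$.
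\end{proof}

\begin{Lemma}\label{lem:rigid}
There is $c=c(n,Y)$ such that, for every unitary representation $V$ of $St_n(\Z\la Y\ra)$ and every $1$-cocycle $b:\Phi_Y\to V$, some $v\in V$ satisfies
\[
\|b(s)-(sv-v)\|\leq c\max_{\rho\ \mathrm{short}}\|b(\rho)\|\quad\text{for all generators $s$ of $\Phi_Y$}.
\]
\end{Lemma}
\begin{proof}
The coboundaries form a closed subspace by property $(T)$. If the claim fails, there is a sequence of representations and cocycles with $\sum_s\|b(s)\|^2=1$ and $\sum_s(s^{-1}-1)b(s)=0$ whose values on the short relators tend to zero. By Corollary~\ref{cor:relations}, their ultralimit is a cocycle of $St_n(\Z\la Y\ra)$. It is nonzero and orthogonal to the coboundaries, contrary to \cite[Theorem 6.2]{EJ}.
\end{proof}

\section{Unitary representations over an ultrapower of a free ring}\label{sec:ultra}

Let $R=\Z\la Y_0\ra$ with $Y_0$ finite, and let $\|r\|_1$ be the sum of the absolute values of the coefficients of $r$. Fix a nonprincipal ultrafilter $\omega$ on the positive integers. For $r=(r_\nu)$ in the ultrapower ${}^*\!R$ define
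\[
\mathrm{sz}(r)=\lim_\omega\max\Big\{0,\ \frac{\deg r_\nu}{\nu},\ \frac{\log_2\|r_\nu\|_1}{\nu^2}\Big\},\qquad A_b=\{r:\mathrm{sz}(r)<b\}\quad(b>0).
\]
Each $A_b$ is an additive subgroup containing $R$. The set $A_b\cdot A_c$ of products lies in $A_{b+c}$. Elements of $A_{b+c}$ need not be finite sums of such products, but unitary representations behave as if they were.

\begin{Lemma}\label{lem:gen}
Let $\pi$ be the representation of $({}^*\!R,+)$ given by an ultraproduct of unitary representations of $(R,+)$. For a vector $\xi$, put $d(S)=\sup_{r\in S}\|\pi(r)\xi-\xi\|$. There is an absolute constant $\kappa$ such that
\[
d(A_{b+c})\leq\kappa\, d(A_b\cdot A_c),\qquad d(A_p)\leq\kappa^{p-1}d(\underbrace{A_1\cdots A_1}_{p})\quad(p=1,2,\ldots).
\]
\end{Lemma}
\begin{proof}
First let $r\in R$ have degree at most $l+l'$, and put $L=\|r\|_1$. Choose $u$ of degree at most $l$ with independent uniform coefficients in $\{0,\ldots,L\}$. Independently, choose $v$ of degree at most $l'$ with uniform coefficients in $\{0,1\}$. We claim that every character $\theta$ of $(R,+)$ satisfies
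\begin{equation}\label{eq:char}
|1-\theta(r)|\leq\kappa_0\,\Ex|1-\theta(uv)|,
\end{equation}
with $\kappa_0$ absolute. Among the words $w=w'w''$ with $|w'|\leq l$ and $|w''|\leq l'$, take one for which $\zeta=\theta(w)$ is farthest from $1$. The left side of \eqref{eq:char} is at most $\min(2,L|1-\zeta|)$. Obtain $u',v'$ by resampling the coefficient of $w'$ in $u$ and that of $w''$ in $v$. Expanding $(u-u')(v-v')$ gives
\[
4\,\Ex|1-\theta(uv)|\geq\Ex|1-\theta((u-u')(v-v'))|=\tfrac12\,\Ex|1-\zeta^{a-a'}|,
\]
where $a,a'$ are independent and uniform in $\{0,\ldots,L\}$. The function $g(m)=|1-\zeta^m|$ is even and subadditive, so $\Ex\, g(a-a')\geq\frac18\max_{0\leq m\leq L}g(m)\geq\frac1{16}\min(1,L|1-\zeta|)$. This proves \eqref{eq:char}.

By the spectral theorem, for any unitary representation $\pi_0$ of $(R,+)$ and any vector $\xi_0$, some choice of $u,v$ satisfies
\begin{equation}\label{eq:finitegen}
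\|\pi_0(r)\xi_0-\xi_0\|\leq\kappa_0\|\pi_0(uv)\xi_0-\xi_0\|.
\end{equation}
The same holds with the ranges of the coefficients of $u$ and $v$ exchanged.

Now let $r\in A_{b+c}$. Choose $0<b'<b$ and $0<c'<c$ with $\mathrm{sz}(r)<b'+c'$. In coordinate $\nu$ put $l=\lceil b'\nu\rceil$, $l'=\lceil c'\nu\rceil$ and $N=2^{\lceil c'\nu^2\rceil}$. There are $2^{O(\nu)}$ words of length at most $l+l'$. So division with remainder gives, for $\omega$-almost all $\nu$,
\[
r_\nu=r'+Nr'',\qquad \|r'\|_1\leq2^{c'\nu^2+O(\nu)},\qquad\|r''\|_1\leq2^{b'\nu^2}.
\]
Apply \eqref{eq:finitegen} to $r''$ and the representation composed with multiplication by $N$. Apply the exchanged version to $r'$. The resulting products $u\cdot Nv$ and $u\cdot v$ define elements of $A_b\cdot A_c$, which proves the first inequality. The second follows by induction, applied to the representations $r\mapsto\pi(rv)$ with $v\in A_1$.
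\end{proof}

Let $W$ be an ultraproduct of unitary representations of $St_n(R)$, so that $St_n({}^*\!R)$ acts on $W$. Let $P_{ij}(b)$ be the projection onto the vectors fixed by $x_{ij}(A_b)$. The triangular argument below is adapted from the Heisenberg group estimates of Lafforgue \cite{La} and Oppenheim \cite{Op}.

\begin{Proposition}\label{prop:admissible}
The projections $P_{ij}(4)$ form an admissible family.
\end{Proposition}
\begin{proof}
Condition (P1) is clear. We check (P2) for $(i,j,k)=(1,2,3)$. The projections $P_{13}(c)$ commute with $x_{12}({}^*\!R)$ and $x_{23}({}^*\!R)$. On $P_{13}(c)W$, the projections $P_{12}(b)$ and $P_{23}(b')$ commute if $b+b'\leq c$. Since $P_{13}(a)$ decreases to $P_{13}(8)$ as $a$ increases to $8$, it suffices to prove
\begin{equation}\label{eq:orth}
P_{12}(4)P_{23}(4)\big(P_{13}(4)-P_{13}(a)\big)=0\qquad(4<a<8).
\end{equation}

Fix $N\geq2$ and divide $[4,a]$ into intervals $[c,c+\eps]$ with $N\eps<8-a$. For one such interval put $Q=P_{13}(c)-P_{13}(c+\eps)$ and
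\[
Q_m=P_{12}(4-m\eps)\,P_{23}(c-4+m\eps)\,Q\qquad(1\leq m\leq N).
\]
These are orthogonal projections. By the commutation just noted,
\[
Q_m\cdots Q_{m'}=P_{12}(4-m\eps)P_{23}(c-4+m'\eps)Q\qquad(m\leq m').
\]
A vector fixed by $x_{12}(A_{4-m\eps})$ and $x_{23}(A_{c-4+(m+1)\eps})$ is fixed by $x_{13}(A_{c+\eps})$, by Lemma~\ref{lem:gen}. So $QW$ contains no such vector except $0$. By \cite[Proposition 4.8]{EJ}, if two abelian subgroups generate a group of class two acting without nonzero invariant vectors, the product of the projections onto their fixed spaces has norm at most $1/\sqrt2$. Thus $\|Q_mQ_{m+1}\|\leq1/\sqrt2$, and
\[
\|P_{12}(4)P_{23}(4)Q\|\leq\|Q_1\cdots Q_N\|\leq2^{-(N-1)/2}.
\]
The spaces $QW$ for different intervals are orthogonal and invariant, so the operator in \eqref{eq:orth} obeys the same bound. Let $N\to\infty$.
\end{proof}

\section{Property $[T_2]$ for $St_n(R)$}

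Let $n\geq4$. Until the end of the proof for free rings, $R=\Z\la Y_0\ra$, $G=St_n(R)$, and
\[
1\to V\to\widetilde G\to G\to1
\]
is an extension by a unitary representation which does not split. We seek a contradiction. We may assume that $V^G=0$ or $V^G=V$.

\subsection{Lifts with controlled defect}
Write $\Phi_s=\Phi_{Y_0\cup\{y_1,\ldots,y_s\}}$. A tuple $\mathbf r\in R^s$ defines a homomorphism $\Phi_s\to G$ by the substitution $y_i\mapsto r_i$. A \emph{system} for $\mathbf r$ is a lift $\ell:\Phi_s\to\widetilde G$ of this homomorphism. Its \emph{defect} is the largest norm of $\ell(\rho)\in V$ over the short relators $\rho$. Let $e(\mathbf r)$ be the infimum of the defects.

Two lifts of one element differ by a vector, whose norm we call their distance. Two systems for $\mathbf r$ differ by a $1$-cocycle of $\Phi_s$. By Lemma~\ref{lem:rigid}, evaluation of cocycles on the short relators has closed range, so the infimum $e(\mathbf r)$ is attained. Proposition~\ref{prop:short} now shows that $e(\emptyset)>0$ for the empty tuple.

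Let $B\subset R$ be finite with $0,\pm1\in B$, and put $\delta(B)=\max_{\mathbf r\in B^5}e(\mathbf r)\geq e(\emptyset)$. Let $B^{[m]}$ be the set of sums of $m$ products of $m$ elements of $B$.

\begin{Proposition}\label{prop:lifts}
There are lifts $\tilde x_{ij}(r)\in\widetilde G$, $r\in R$, on which every Steinberg relator with parameters in $B^{[m]}$ takes a value of norm at most $c_m\delta(B)$, for all $m$. The constants $c_m$ do not depend on $B$.
\end{Proposition}
\begin{proof}
Put $\delta=\delta(B)$; implied constants below are independent of $B$. Fix a system $\ell_0$ for the empty tuple with defect at most $\delta$. Call a system \emph{based} if it extends $\ell_0$. We use two facts.

(i) A tuple of at most five elements of $B$ has a based system of defect $O(\delta)$. Indeed, take a system of defect at most $\delta$. By Lemma~\ref{lem:rigid}, after conjugation by a vector it is within $O(\delta)$ of $\ell_0$ on the generators of $\Phi_0$. Replace its values there by those of $\ell_0$.

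(ii) Two based systems for the same $s$-tuple with defects at most $\eta$ are within $O_s(\eta)$ on the generators. Indeed, their difference is within $O_s(\eta)$ of the coboundary of a vector $v$, and vanishes on $\Phi_0$. By property $(T)$ of $G$, the vector $v$ is within $O_s(\eta)$ of $V^G$.

It follows that every $\mathbf b\in B^s$ has a based system $\ell_{\mathbf b}$ of defect $O(\delta)$. To see this, choose a system as in (i) for each set $I$ of at most five of the variables $y_i$. Take the lift of $x_{ij}(w)$ from the system whose set $I$ consists of the variables occurring in $w$. A short relator involves at most five variables. By (ii), the lifts in it are within $O(\delta)$ of those of a single system from (i).

For each $r\in R$, choose a based system $\ell^r$ for the $1$-tuple $(r)$ whose defect is within $\delta$ of the infimum over based systems. Put $\tilde x_{ij}(r)=\ell^r(x_{ij}(y_1))$.

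Let $f\in\Z\la y_1,\ldots,y_s\ra$. The substitution $y_1\mapsto f$ is covered by a homomorphism $\phi_f:\Phi_1\to\Phi_s$ which is the identity on $\Phi_0$. By Corollary~\ref{cor:relations}, $\ell_{\mathbf b}\phi_f$ is a based system for $(f(\mathbf b))$ of defect $O_f(\delta)$. So $\ell^{f(\mathbf b)}$ also has defect $O_f(\delta)$. By (ii), $\tilde x_{ij}(f(\mathbf b))$ is within $O_f(\delta)$ of $\ell_{\mathbf b}\phi_f(x_{ij}(y_1))$.

Any two elements of $B^{[m]}$ have the form $f_1(\mathbf b),f_2(\mathbf b)$, where $\mathbf b\in B^{2m^2}$ and $f_1,f_2$ depend only on $m$. Apply the last paragraph to $f_1$, $f_2$, $f_1+f_2$ and $f_1f_2$. The value of a Steinberg relator is then within $O_m(\delta)$ of $\ell_{\mathbf b}(\rho)$, for one of finitely many relations $\rho$ depending only on $m$. Corollary~\ref{cor:relations} completes the proof.
\end{proof}

\subsection{The limit extension}
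Apply Proposition~\ref{prop:lifts} to each of the sets
\[
B_\nu=\{r\in R:\deg r\leq\nu,\ \|r\|_1\leq2^{\nu^2}\},
\]
and put $\delta_\nu=\delta(B_\nu)$. Let $W$ be the ultraproduct of the Hilbert spaces $(V,\|\cdot\|/\delta_\nu)$. Let $\bB\subset{}^*\!R$ be the ultraproduct of the $B_\nu$, and let $\bR=\bigcup_m\bB^{[m]}$ be the ring it generates. Then $R\subseteq A_1\subseteq\bB$, and $\mathrm{sz}\leq1$ on $\bB$. Call a subset of $\bR$ \emph{bounded} if it lies in some $\bB^{[m]}$. A set of unitriangular matrices is bounded if its set of entries is.

The chosen lifts define elements $\tilde x_{ij}(r)$, $r\in\bR$, of the algebraic ultrapower ${}^*\widetilde G$. In $St_n(\bR)\times{}^*\widetilde G$, take the subgroup generated by the pairs $(x_{ij}(r),\tilde x_{ij}(r))$ and by the sequences of vectors of norm $O(\delta_\nu)$. Divide it by the sequences of norm $o(\delta_\nu)$ along $\omega$. By Proposition~\ref{prop:lifts} we obtain an extension
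\[
1\to W\to\Gamma\to St_n(\bR)\to1,
\]
with lifts $\tilde x_{ij}(r)$ on which the Steinberg relators are bounded when the parameters are bounded.

Fix an ordering of the pairs $(i,j)$. A unitriangular element $g$ is uniquely a product of root elements in that order, with parameters polynomial in the entries of $g$. Let $\tilde g$ be the product of their lifts. Multiplying two such normal forms takes a fixed number of Steinberg relations. So on each unitriangular group the cocycle $\tilde g\tilde h\widetilde{gh}^{-1}$ is bounded on bounded sets. Call a splitting $\sigma$ over a unitriangular subgroup \emph{tame} if $\sigma(g)\tilde g^{-1}$ is bounded on bounded sets.

\subsection{Splittings over nilpotent subgroups}
A face $F$ orders the indices into blocks of equal coordinates. If the block of $j$ lies $h\geq1$ steps below that of $i$, consider the root subgroup $x_{ij}(\bR\cap A_{4h})$. The product $N_F$ of these subgroups is a nilpotent group, and $N_E\subseteq N_F$ for $E\leq F$. For the admissible family $P_{ij}(4)$ we have
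\begin{equation}\label{eq:fixed}
W^{N_F}=W_F.
\end{equation}
Indeed, $\bR\cap A_4$ contains all products of four elements of $A_1$, so Lemma~\ref{lem:gen} gives $W^{N_F}\subseteq W_F$. Conversely, commutators and the same lemma show by induction on $h$ that $W_F$ is fixed by each of the groups $x_{ij}(A_{4h})$.

\begin{Proposition}\label{prop:tame}
There is a tame splitting of $\Gamma$ over $N=N_F$, and any two are conjugate by an element of $W$.
\end{Proposition}
\begin{proof}
List the root subgroups of $N$ as $X_1,X_2,\ldots$ in order of decreasing $h$. The groups $Z_a=X_1\cdots X_a$ form a central series. The module $W$ is the finite orthogonal sum of $W^N$ and the spaces $W^{Z_{a-1}}\ominus W^{Z_a}$. It suffices to treat the quotient extension $\Gamma'$ of $N$ by each summand $W'$. Put $Z=N$ for the first summand and $Z=Z_{a-1}$ for the others. Thus $Z$ acts trivially on $W'$.

Since $\Z\subseteq\bB$, every finitely generated subgroup of $N$ is bounded, and so is the set of all powers of the elements of a bounded set. On a finitely generated subgroup of $Z$ the cocycle is therefore bounded. Averaging it with an invariant mean gives a splitting whose distance from $g\mapsto\tilde g$ is at most the supremum of the cocycle. A splitting at bounded distance is unique, as there is no nonzero bounded homomorphism to $W'$. These splittings thus combine into a splitting $\sigma$ over $Z$, which is tame by the estimate on cyclic subgroups. By uniqueness, $\sigma(Z)$ is normal in $\Gamma'$. This settles the case $Z=N$.

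In the other cases write $X_a=x_{ij}(\bR\cap A_p)$. Let $\Ex$ denote averaging, in the weak sense, over $z=x_{ij}(u_1\cdots u_p)$ with respect to an invariant mean on the abelian group of tuples $(u_1,\ldots,u_p)$ of elements of $A_1$. These elements $z$ form a bounded set. The operator $T=\Ex\,z$ on $W'$ commutes with $N$.

We claim that $T-1$ is invertible. For $a_1,\ldots,a_p\in A_1$, the product $a_1\cdots a_p$ is the alternating sum of the $2^p$ products $(u_1+\eps_1a_1)\cdots(u_p+\eps_pa_p)$ with $\eps_l\in\{0,1\}$. A vector $\xi\in W'$ is orthogonal to the fixed space of $x_{ij}(A_p)$. So Lemma~\ref{lem:gen} and invariance of the mean give
\[
\|\xi\|\leq d(A_p)\leq\kappa^{p-1}d(A_1\cdots A_1)\leq\kappa^{p-1}2^p\,\Ex\|z\xi-\xi\|.
\]
As $2\,\mathrm{Re}\la(1-T)\xi,\xi\ra=\Ex\|z\xi-\xi\|^2$, the claim follows.

For $z\in X_a$ and $\gamma\in\Gamma'$ above $g\in N$, put
\[
\beta_z(\gamma)=[\tilde z,\gamma]\,\sigma([z,g])^{-1}\in W'.
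\]
This is the commutator with $\tilde z$ in $\Gamma'/\sigma(Z)$, so $\beta_z$ is a $1$-cocycle on $\Gamma'$. Then $\beta=\Ex\,\beta_z$ is a $1$-cocycle whose restriction to $W'$ is $T-1$. Its zero set is therefore a complement to $W'$. The resulting splitting is tame, because $\beta(\tilde g)$ is bounded on bounded sets.

Two tame splittings differ by a $1$-cocycle $b$ which is bounded on bounded sets. It vanishes on $Z$, so $(z-1)b(g)=(g-1)b(z)$ for $z\in X_a$. Averaging gives $b(g)=(g-1)(T-1)^{-1}\Ex\, b(z)$, and $b$ is a coboundary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $K$ be the complex of the family $P_{ij}(4)$. We have $H_{n-3}(K)=0$. If $V^G=V$, this holds because $K=W\otimes\cC$. If $V^G=0$, then $G$ has no almost invariant vectors in $W$. For $F\neq0$, the spaces $W_F$ and $W_{-F}$ are fixed by two subgroups which together generate $G$. Hence $\|P_FP_{-F}\|<1$, and Theorem~\ref{thm:exact} applies since $n-3\geq1$.

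Orient the chambers coherently, and choose a tame splitting $\sigma_C$ over $N_C$ for each chamber $C$. A face $F$ of dimension $n-2$ lies between chambers $C^\pm$ with $[C^\pm:F]=\pm1$. By Proposition~\ref{prop:tame}, some $\xi_F\in W$ conjugates $\sigma_{C^-}$ to $\sigma_{C^+}$ on $N_F$. Put $\xi=\sum\xi_F\otimes[F]$.

The coefficient of $\partial\xi$ at a face $E$ is the signed sum of the $\xi_F$ around $E$. It conjugates a splitting over $N_E$ to itself, so it lies in $W_E$ by \eqref{eq:fixed}. Thus $\partial\xi$ is a cycle in $K_{n-3}$, and $\partial\xi=\partial\xi'$ with $\xi'\in K_{n-2}$. Subtracting $\xi'$ preserves the defining property of the $\xi_F$, so we may assume that $\partial\xi=0$. Then $\xi=\partial\eta$ in $W\otimes\cC$. After conjugating each $\sigma_C$ by $-\eta_C$, the splittings of adjacent chambers agree on the group of their common facet.

The chambers in the half-space $t_i>t_j$ are connected by galleries inside it. So, for $r\in\bR\cap A_4$, the element $\sigma_C(x_{ij}(r))$ is the same for all of them. Call it $x'_{ij}(r)$.

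Choose $\mathbf r_\nu\in B_\nu^5$ with $e(\mathbf r_\nu)=\delta_\nu$, and let $\mathbf r\in\bB^5$ be the resulting tuple. If $|w|\leq3$, then $w(\mathbf r)\in\bR\cap A_4$. Each short relation takes place in a single group $N_C$, so the elements $x'_{ij}(w(\mathbf r))$ satisfy all the short relations. Their coordinates are systems for the $\mathbf r_\nu$ of defect $o(\delta_\nu)$ along $\omega$. This contradiction proves the theorem for free rings.

Now let $R/I$ be a quotient of the free ring $R$, and let $V$ be a unitary representation of $St_n(R/I)$. The kernel $N$ of $G\to St_n(R/I)$ is normally generated by the $x_{ij}(I)$. By the five-term exact sequence, $H^2(St_n(R/I),V)$ is a quotient of $\Hom_G(N^{ab},V)$. Let $\phi$ be such a homomorphism and $a\in I$. The elements $x_{ij}(a)x_{ik}(a)^m$, $m\in\Z$, are all conjugate, so $\|\phi(x_{ij}(a))+m\phi(x_{ik}(a))\|$ is constant. Hence $\phi(x_{ik}(a))=0$, and $\phi=0$. \qed

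\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $K_2(n,R)$ be the kernel of $St_n(R)\to EL_n(R)$. The five-term sequence gives
\[
H^2(EL_n(R),V)\cong\Hom_{EL_n(R)}(K_2(n,R)^{ab},V).
\]
For commutative $R$ and $n\geq4$ the kernel is central \cite{vdK}, which proves (a). In (b), the group $St_n(R)$ is finitely presented \cite{KM}, and a finitely presented group with $[T_2]$ is Frobenius stable \cite[Theorem 5.1]{DGLT}.
\end{proof}

\section{Algebras over finite fields}

Let $n\geq3$, $q\geq4$, let $R\neq0$ be a finitely generated $\Fq$-algebra, and put $G=St_n(R)$. Choose a finite-dimensional generating subspace $R_1$ containing $1$. For $a\geq0$ let $R_a$ be the span of the products of $a$ elements of $R_1$, and put $R_a=0$ for $a<0$.

\subsection{Finite subgroups attached to alcoves}
An \emph{affine root} is a function $\alpha=t_i-t_j-a$ on $\mathbb A$, with $a\in\Z$. Put $X_\alpha=x_{ij}(R_a)$, and call $\alpha$ \emph{linear} if $a=0$. The zero sets of the affine roots triangulate $\mathbb A$; the maximal simplices are \emph{alcoves}. For an open simplex $\sigma$ put
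\[
U_\sigma=\la X_\alpha:\alpha>0\text{ on }\sigma\ra,\qquad G_\sigma=\la X_\alpha:\alpha\geq0\text{ on }\sigma\ra.
\]
Recall that $St_n(\Fq)=SL_n(\Fq)$. Hence $G_\sigma=L_\sigma\ltimes N_\sigma$, where $L_\sigma=\prod_ISL_I(\Fq)$ is the product over the blocks $I$ of equal coordinates on $\sigma$, and $N_\sigma$ is generated by those $X_\alpha$ above with $t_i>t_j$. So $G_\sigma$ is finite and embeds in $EL_n(R)$. Let $\deg$ be the degree defined by the $R_a$. For $t\in\sigma$, the matrices with $\deg r_{ij}\leq t_i-t_j$ form a ring $\mathfrak o_\sigma$, and those with strict inequalities form an ideal $\mathfrak m_\sigma$. Thus $U_\sigma=1+\mathfrak m_\sigma$ is normal in $G_\sigma$.

Let $C_0$ be the alcove $t_1>\cdots>t_n>t_1-1$. For an alcove $C$, let $\Pi(C)$ consist of the $n$ affine roots which vanish on a facet of $C$ and are negative on $C$. Their Dynkin diagram is a cycle. Let $J(C)$ consist of those which are also negative on $C_0$. Then $\alpha(0)\leq0$ for $\alpha\in J(C)$, and $J(C)=\Pi(C)$ only for $C=C_0$.

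For $J\subseteq J(C)$ with $J\neq\Pi(C)$, let $\sigma_J$ be the face of $C$ cut out by $J$. It has dimension $n-1-|J|$, and we write $G_J=G_{\sigma_J}$. Put $G_{\Pi(C_0)}=G$. In all cases
\begin{equation}\label{eq:generate}
G_J=\la U_C,\ X_\alpha:\alpha\in J\ra.
\end{equation}
Indeed, a root which vanishes on $\sigma_J$ and is negative on $C$ is the sum of an interval of $J$, and $R_aR_b$ spans $R_{a+b}$ for $a,b\geq0$. For $J=\Pi(C_0)$ the right side contains $SL_n(\Fq)$ and $x_{1n}(R_1)$.

\begin{Lemma}\label{lem:cube}
Let $A\subseteq J'\subseteq J(C)$, and let $V$ be a unitary representation of $G_{J'}$. Consider the complex $\bigoplus_{A\subseteq J\subseteq J'}V^{G_J}$ whose differential is the alternating sum of the inclusions obtained by deleting one element of $J$. It is exact except at the term $J=A$.
\end{Lemma}
\begin{proof}
We use the decomposition theorem \cite[Theorem 2.6]{GO}. Let $V_\alpha$ be finitely many closed subspaces of a Hilbert space, and put $V_J=\bigcap_{\alpha\in J}V_\alpha$. Suppose that the matrix with diagonal entries $1$ and off-diagonal entries $-c_{\alpha\beta}$ is positive definite, where $c_{\alpha\beta}=\|P_{V_\alpha}P_{V_\beta}-P_{V_\alpha\cap V_\beta}\|$. Then there are subspaces $V^{(J)}$ with $V_J=\bigoplus_{J''\supseteq J}V^{(J'')}$ for all $J$.

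Take $V_\alpha=V^{G_{\{\alpha\}}}\subseteq V^{U_C}$, so that $V_J=V^{G_J}$ by \eqref{eq:generate}. Given the decomposition, each $V^{(J'')}$ with $J''\supsetneq A$ contributes the augmented complex of a simplex, which is acyclic. It remains to estimate $c_{\alpha\beta}$. This is done in the finite group $\bar G=G_\sigma/U_\sigma$, where $\sigma=\sigma_{\{\alpha,\beta\}}$.

If $\alpha,\beta$ are not adjacent, then $X_{\pm\alpha}$ commutes with $X_{\pm\beta}$ and $c_{\alpha\beta}=0$. For adjacent roots there are three cases.

\emph{Both roots are linear.} Then $\bar G=SL_3(\Fq)$, and the two subgroups are the stabilizers of a vector and of a covector annihilating it. Their coset graph is the incidence graph of the projective plane with each vertex repeated $q-1$ times. So $c_{\alpha\beta}\leq\sqrt q/(q+1)$.

\emph{Only $\alpha$ is linear.} Then $\bar G=SL_2(\Fq)\ltimes(M\oplus M)$, where $M=R_a/R_{a-1}$ is the image of $X_\beta$. Let $\xi\in V_\alpha$ be orthogonal to $V_\alpha\cap V_\beta$. It is orthogonal to the fixed space of $M\oplus M$. Any two of the $q+1$ conjugates of $M$ generate $M\oplus M$. So the projections of $\xi$ onto their fixed spaces are pairwise orthogonal, and they have equal norms. Hence $c_{\alpha\beta}\leq1/\sqrt{q+1}$.

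\emph{Neither root is linear.} Then $\bar G$ is generated by the images $M,M'$ of $X_\alpha,X_\beta$, with central $\Fq$-bilinear commutator. In an irreducible representation, the elements of $M'$ commuting with $M$ form an $\Fq$-subspace $M''$. The averaging projections satisfy $P_MP_{M'}P_M=[M':M'']^{-1}P_MP_{M''}$. Either $P_M$ and $P_{M'}$ commute or this index is at least $q$. Hence $c_{\alpha\beta}\leq1/\sqrt q$ (compare \cite[Section 4]{EJ}).

All these bounds are at most $1/2$. If $J'$ is a union of paths, the matrix is positive definite by comparison with the Cartan matrix of type $A$. If $J'=\Pi(C_0)$, only one root is not linear. All bounds are then less than $1/2$, and the matrix is strictly diagonally dominant.
\end{proof}

Every simplex equals $\sigma_J$ for exactly one pair $(C,J)$, where $C$ is the alcove nearest to $C_0$ among those containing it. Enumerate the alcoves by increasing gallery distance from $C_0$. The simplices belonging to the first $m$ alcoves form a subcomplex. This filters the simplicial cochains with any coefficient system, with one \emph{layer} for each alcove. If all layers are exact in degree $j$, so is the whole complex: a primitive is found one layer at a time.

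\subsection{Proof of Theorem~\ref{thm:free}}
Let $R=\Fq\la y_1,\ldots,y_d\ra$ with its usual degree. Let $D\subset\mathbb A$ be the sector $t_1\geq\cdots\geq t_n$, and let $T$ be the diagonal subgroup of $GL_n(\Fq)$. The unit group of $\mathfrak o_\sigma$ is $TG_\sigma$.

\begin{Proposition}\label{prop:soule}
The group $GL_n(R)$ acts on a contractible simplicial complex with strict fundamental domain $D$ and stabilizers $TG_\sigma$.
\end{Proposition}
\begin{proof}
Consider exhaustive increasing filtrations $\Lambda=(\Lambda_a)_{a\in\Z}$ of the right module $R^n$ by subspaces, with $\Lambda_aR_1\subseteq\Lambda_{a+1}$ and $\Lambda_a=0$ for small $a$. Call $\Lambda$ \emph{free} if $\mathrm{gr}\,\Lambda$ is a free graded module. Equivalently, $\Lambda_a=\bigoplus_ie_iR_{a+t_i}$ for a basis $(e_i)$ and some $t\in\Z^n$. Over a free algebra, graded submodules of such free graded modules are free \cite{Co}. Since $\mathrm{gr}(\Lambda\cap\Lambda')$ embeds in $\mathrm{gr}\,\Lambda\oplus\mathrm{gr}\,\Lambda'$, free filtrations are closed under intersection.

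Put $\Lambda[m]_a=\Lambda_{a-m}$. Let $\Delta$ be the complex whose simplices are the chains of free filtrations
\[
\Lambda^0\supsetneq\cdots\supsetneq\Lambda^p\supseteq\Lambda^0[1].
\]
Fix a vertex $\Theta$. The maps $f_m(\Lambda)=\Lambda\cap\Theta[m]$ are simplicial. Consecutive maps are homotopic, because $f_m(\Lambda^0),\ldots,f_m(\Lambda^i),f_{m+1}(\Lambda^i),\ldots,f_{m+1}(\Lambda^p)$ span a simplex. On a finite subcomplex, $f_m$ is the inclusion for $m\ll0$ and is constant for $m\gg0$. So $\Delta$ is contractible.

Given a simplex, put $\Lambda^{p+1}=\Lambda^0[1]$. Each $\Lambda^i/\Lambda^{i+1}$ is a graded submodule of a shift of $\mathrm{gr}\,\Lambda^{i+1}$, and so is free. Lifts of homogeneous bases of these quotients form a basis of $R^n$ adapted to all the $\Lambda^i$. After permuting this basis, the simplex is a translate of a simplex in the standard triangulation of $\widetilde D=\{t\in\mathbb R^n:t_1\geq\cdots\geq t_n\}$. Distinct vertices of $\widetilde D$ have non-isomorphic graded modules. So $\widetilde D$ is a strict fundamental domain.

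The stabilizer of $t\in\widetilde D$ is the unit group of $\mathfrak o_\sigma$, where $\sigma$ contains the image of $t$ in $D$. It does not change along the diagonal direction. Hence $\Delta$ is the product of a line and the required complex.
\end{proof}

Since the complex is connected, $GL_n(R)=T\cdot EL_n(R)$, and $EL_n(R)$ is normal of finite index. By Shapiro's lemma it suffices to prove $[T_{n-2}]$ for $GL_n(R)$. The stabilizers are finite, so $H^*(GL_n(R),V)$ is computed by the complex $\prod_{\sigma\subset D}V^{TG_\sigma}$.

If $EL_n(R)$ acts trivially, these are constant coefficients on the contractible space $D$. We may therefore assume that $V^{EL_n(R)}=0$. Averaging over $T$ exhibits our complex as a direct summand of $\prod_{\sigma\subset D}V^{G_\sigma}$. By convexity, the alcove to which a simplex of $D$ belongs lies in $D$. Each layer is thus the complex of Lemma~\ref{lem:cube} with $A=\emptyset$ and $J'=J(C)$; for $C_0$ the missing term is $V^G=0$. So every layer is exact below degree $n-1$. \qed

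\subsection{Proof of Theorem~\ref{thm:volodin}}
We first consider the space $X_m(\Fq)$, $m\geq2$, and its covering $\widetilde X_m$ with deck group $SL_m(\Fq)$. For a face $F$ as in Section~2, let $U_F\subseteq SL_m(\Fq)$ be generated by the root subgroups with $t_i>t_j$ on $F$. The faces $F$ for which $BU_F$ contains a given simplex of $X_m(\Fq)$ fill a nonempty open convex cone. Their dual cells therefore form a contractible complex. Hence, for a finite-dimensional unitary representation $V$, the double complex $\prod_FC^*(BU_F;V)$, graded by the codimension of $F$, computes the cohomology of $X_m(\Fq)$. As the $U_F$ are finite,
\begin{equation}\label{eq:finitefield}
H^j(X_m(\Fq);V)=H_{m-1-j}(K),
\end{equation}
where $K$ is built from the fixed spaces of the root subgroups. These form an admissible family. Theorem~\ref{thm:exact} applies when $V$ has no invariant vectors, and $K=V\otimes\cC$ when $V$ is trivial. So $\widetilde X_m$ has complex homology $\mathbb C$ in degree $0$, some module $Z_m$ in degree $m-1$, and nothing else.

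\emph{Part (a).} Put $X_\sigma=\bigcup_CBU_C$, the union over the alcoves containing $\sigma$ in their closure. For a simplex $s$ of $X_n(R)$, the $\sigma$ with $s\in X_\sigma$ form a nonempty convex subcomplex of $\mathbb A$. It is cut out by the inequalities $t_i-t_j\geq\deg r_{ij}$ for the nonzero off-diagonal entries of the matrices in $s$. Thus $\prod_\sigma C^*(X_\sigma;V)$, graded by $\dim\sigma$, computes $H^*(X_n(R);V)$. It suffices to show that the layer of each alcove $C$ has no cohomology below degree $n-1$. We use its spectral sequence, with first page $\bigoplus_JH^*(X_{\sigma_J};V)$.

We have $X_\sigma=\bigcup_UB(U\ltimes N_\sigma)$, where $U$ runs over the products of unitriangular subgroups of the factors of $L_\sigma$. The inclusion $\subseteq$ is clear. For the reverse inclusion, use the alcoves containing $(1+\eps)t+\eps^2t'$ with $t\in\sigma$ and $t'$ generic. The covering of $X_\sigma$ with deck group $G_\sigma$ is thus a union of contractible pieces indexed by the cosets of the $UN_\sigma$, whose intersections are empty or contractible. Hence the split surjection $G_\sigma\to L_\sigma$ induces a homotopy equivalence from this covering to $\prod_I\widetilde X_{|I|}$.

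Since $\alpha(0)\leq0$ on $J(C)$, the blocks $I$ of $\sigma_J$ with $|I|\geq2$ correspond to the connected components of the set of linear roots in $J$. For a union $A$ of such components, let $Z_A$ be the tensor product of the corresponding $Z_{|I|}$. The K\"unneth formula gives
\[
H^l(X_{\sigma_J};V)=\bigoplus_{|A|=l}(Z_A^*\otimes V)^{G_J}.
\]
If a block of size $m$ splits into blocks of sizes $m_1,m_2$, the map $\widetilde X_{m_1}\times\widetilde X_{m_2}\to\widetilde X_m$ is zero on homology of positive degree, for degree reasons. (Here $\widetilde X_1$ is a point.) So deleting a root from $J$ maps the summand of $A$ by inclusion into the summand of $A$ if that root is not in $A$, and kills it otherwise.

The first page therefore splits according to $A$. The part belonging to $A$ is indexed by the $J\neq\Pi(C)$ with $A\subseteq J\subseteq J'$, where $J'$ is $J(C)$ without the linear roots outside $A$ that are adjacent to $A$. If $J'\neq\Pi(C)$, then $Z_A^*\otimes V$ is a unitary representation of the finite group $G_{J'}$, and Lemma~\ref{lem:cube} applies. If $J'=\Pi(C)$, then $C=C_0$ and there are two possibilities. Either $A=\emptyset$, and the lemma applies since $V^G=0$; or $A$ consists of all linear roots of $\Pi(C_0)$, and $J=A$ is the only term. In every case the second page is concentrated at $J=A$, in total degree $(n-1-|A|)+|A|=n-1$.

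\emph{Part (b).} Let $\mathcal V_n$ be the covering of $X_n(R)$ with deck group $EL_n(R)$. By Suslin's stability theorem \cite{Su}, the map $\pi_l(\mathcal V_n)\to\pi_l(\mathcal V_\infty)$ is surjective for $l\leq n-r$ and bijective for $l<n-r$. Also, $EL_\infty(R)$ acts trivially on the homology of $\mathcal V_\infty$ (see \cite{Su}). Hence $EL_n(R)$ acts trivially on $H_l(\mathcal V_n;\mathbb C)$ for $l<n-r$.

Let $V$ be a unitary representation of $EL_n(R)$ without nonzero invariant vectors. In the spectral sequence of the covering, $E_2^{p,l}$ is a product of copies of $H^p(EL_n(R),V)$ for $l<n-r$. By induction on $j\leq n-r$, the group $H^j(EL_n(R),V)$ embeds in $H^j(X_n(R);V)=0$. \qed

\subsection{What remains open}
We expect Theorem~\ref{thm:volodin}(a) to hold for every finitely generated ring, but we have not proved this. In particular, we have no result in degrees $j\geq3$ for rings of characteristic zero or for general algebras over $\mathbb F_2$ and $\mathbb F_3$. Theorem~\ref{thm:exact} and Section~\ref{sec:ultra} already cover all degrees. The main missing ingredient is a higher-dimensional version of Proposition~\ref{prop:short} in the range $j\leq n-2$.

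\end{document}
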